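\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\weakly}{\rightharpoonup}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bF}{\mathbb F}
\newcommand{\loc}{{\rm loc}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title{A variational approach to Yang-Mills evolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{58E15, 35K55, 35L71, 49J45}
\keywords{Yang-Mills flow, hyperbolic Yang-Mills equations, variational method, weak solutions, partial regularity}

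\begin{abstract}
We construct global weak solutions of the Yang-Mills flow and of the hyperbolic Yang-Mills equations in every dimension, for every compact structure group and all data of finite energy. They arise as limits of minimizers of Weighted Inertia-Dissipation-Energy (WIDE) functionals. On an $n$-dimensional manifold, the solution of the flow is smooth up to gauge outside a closed set whose time slices have finite $(n-4)$-dimensional measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the equation
\begin{equation}\label{eq:YM}
\rho\,\partial_t^2A+\nu\,\partial_tA+d_A^*F_A=0
\end{equation}
for a time-dependent connection $A$, with curvature $F_A$, on a principal bundle over an $n$-dimensional manifold $M$. For $(\rho,\nu)=(0,1)$ this is the {\it Yang-Mills flow}. For $(\rho,\nu)=(1,0)$, together with the Gauss law $d_A^*\partial_tA=0$, it is the {\it hyperbolic Yang-Mills system} in temporal gauge. If $n\ge5$ both problems are supercritical, and smooth solutions can break down in finite time \cite{CST,Naito}. The question is whether solutions exist for all times in a weak sense. We answer it by minimizing
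\begin{equation}\label{eq:I}
I^\eps(A)=\int_0^\infty\!\!\int_M\e^{-t/\eps}\Big\{\frac\rho2|\partial_t^2A|^2+\frac{\nu}{2\eps}|\partial_tA|^2+\frac1{2\eps^2}|F_A|^2\Big\}\,dx\,dt
\end{equation}
among trajectories with prescribed initial data. This is the method that {\sc Ortiz, Schmidt, \& Stefanelli} \cite{OSS} applied to the Navier-Stokes system.

A critical point of $I^\eps$ formally satisfies
\[
\rho\,(1-\eps\partial_t)^2\partial_t^2A+\nu\,(1-\eps\partial_t)\partial_tA+d_A^*F_A=0,
\]
which turns into \eqref{eq:YM} for $\eps=0$. We show the following.
\vspace{2mm}
\begin{center}
\begin{minipage}{0.85\linewidth}
In every dimension, minimizers of $I^\eps$ exist (Proposition \ref{prop:min}) and accumulate at a global weak solution of \eqref{eq:YM} as $\eps\to0$ (Theorem \ref{thm:main}). In the case of the flow, this solution is smooth up to gauge away from a closed set of codimension at least four (Theorem \ref{thm:reg}).
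\end{minipage}
\end{center}
\vspace{2mm}

The flow is globally smooth for $n\le3$ by {\sc R\aa de} \cite{Rade}. For $n=4$, {\sc Struwe} \cite{Struwe} developed a theory of weak solutions and {\sc Waldron} \cite{Waldron} excluded finite-time singularities. In higher dimensions there are global results under structural assumptions, for instance by {\sc Donaldson} \cite{Donaldson} for holomorphic bundles over K\"ahler manifolds. Equivariant weak solutions were studied by {\sc Gastel} \cite{Gastel}. Monotonicity and small-energy estimates for smooth flows are due to {\sc Chen \& Shen} \cite{ChenShen} and {\sc Hamilton} \cite{Hamilton}, and singular limits of smooth flows are analyzed in \cite{HongTian,KS}. To our knowledge, no counterpart for general data of the theorem of {\sc Chen \& Struwe} \cite{ChenStruwe} on the harmonic map flow was available for $n\geq5$. Theorems \ref{thm:main} and \ref{thm:reg} supply it.

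The hyperbolic system is globally well posed for $n=3$, by {\sc Eardley \& Moncrief} \cite{EM} and {\sc Klainerman \& Machedon} \cite{KM}. For $n=4$ the same holds below the energy threshold, by {\sc Oh \& Tataru} \cite{OT}. In high dimensions, {\sc Krieger \& Sterbenz} \cite{KrSt} treat small data. Theorem \ref{thm:main} covers large data in all dimensions, and corresponds to the result of {\sc Shatah} \cite{Shatah} on wave maps into spheres.

The obstacle in both cases is that the energy controls $A$ and $F_A$ in $L^2$ only, while the equation contains the products $A\wedge A$ and $[A,F_A]$. The gauges of {\sc Uhlenbeck} \cite{Uhlenbeck} require curvature in $L^{n/2}$. {\sc Chen \& Giron} \cite{ChenGiron} obtain weak continuity of the curvature for connections bounded in $L^p$, $p>2$. Closest to our setting are the {\it weak connections} of {\sc Petrache \& Rivi\`ere} \cite{PR}, which are $L^2$ connections with $L^2$ curvature subject to a slicing condition. They proved a closure theorem modulo gauge and solved the static minimization problem. {\sc Caniato \& Rivi\`ere} \cite{CR} established small-energy regularity for stationary weak connections in dimension five, after {\sc Meyer \& Rivi\`ere} \cite{MR} and {\sc Tao \& Tian} \cite{TT} had done so under approximability or admissibility assumptions.

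Our proofs rest on two facts about arbitrary $L^2$ connections with $L^2$ curvature. First, both products pass to weak limits in the equation, provided the test functions are rotated along with the connections (Proposition \ref{prop:weak}). Second, small-energy regularity holds in this class in every dimension (Proposition \ref{prop:ell}). To use these facts one needs approximate solutions that admit rough, gauge-rotated test functions and obey a monotonicity formula, although they may be singular. Minimality provides both properties.

Exponentially weighted minimization was used by {\sc Ilmanen} \cite{Ilmanen} for mean curvature flow, and we borrow his interpretation of minimizers as translating solutions. For waves, the method was conjectured by {\sc De Giorgi} \cite{DG} and justified by {\sc Serra \& Tilli} \cite{ST}. Recent developments include anisotropic curvature flows \cite{ADMS} and gradient flows in metric spaces \cite{GQ}.

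\section{Weighted Inertia-Dissipation-Energy functionals for connections}\label{sec:WIDE}

Let $M$ be a closed Riemannian manifold of dimension $n\ge2$, or $M=\R^n$. Let $G\subset O(N)$ be a compact Lie group with Lie algebra $\mathfrak g$, and let $P\to M$ be a principal $G$-bundle. Matrices carry the Euclidean norm, so that $\Ad(g)\xi=g\xi g^{-1}$ is an isometry. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(M)$.

In a local trivialization, an $L^2_\loc$ connection is a $\mathfrak g$-valued $1$-form $A\in L^2_\loc$. Its curvature is the distribution $F_A=dA+A\wedge A$. We set $\nabla_A\zeta=d_A\zeta=d\zeta+[A,\zeta]$ on $\mathfrak g$-valued functions and $d_A\varphi=d\varphi+[A\wedge\varphi]$ on $1$-forms. The energy is
\[
Y(A)=\tfrac12\|F_A\|^2\ \text{ if }F_A\in L^2,\qquad Y(A)=\infty\ \text{ otherwise}.
\]
The WIDE functional of a system weights inertia, dissipation, and energy by $1$, $\eps^{-1}$, and $\eps^{-2}$, and integrates their sum against $\e^{-t/\eps}$, see \cite[Section 2]{OSS}. With dissipation $\frac\nu2\|\partial_tA\|^2$ and energy $Y$ this gives \eqref{eq:I}. No stabilizing term will be needed.

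A map $g\in H^1_\loc$ with values in $G$ acts by $g\cdot A=gAg^{-1}-dg\,g^{-1}$, that is,
\begin{equation}\label{eq:dg}
dg=gA-(g\cdot A)g.
\end{equation}
If $F_A\in L^1_\loc$, then $dA\in L^1_\loc$, and for $\zeta\in H^1_\loc\cap L^\infty$ we have
\begin{equation}\label{eq:cov}
F_{g\cdot A}=\Ad(g)F_A,\qquad \nabla_{g\cdot A}\Ad(g)\zeta=\Ad(g)\nabla_A\zeta .
\end{equation}
Indeed, these identities only use the product rule. It is justified by mollifying $g$ and $g^{-1}=g^\top$, as the mollifications converge in $H^1_\loc$ and boundedly almost everywhere.

A trajectory $t\mapsto A(t)$ can be seen as a connection $\bA$ over $(0,\infty)\times M$ which is {\it temporal}, meaning that it has no $dt$-component. Its curvature is $\bF=F_A+dt\wedge\partial_tA$. For $\rho=0$, put $\lambda=\eps^{-1/2}$ and $z=\lambda t$, and use the product metric in the variables $(z,x)$. Then
\begin{equation}\label{eq:cyl}
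|\bF|^2=|F_A|^2+\eps|\partial_tA|^2,\qquad I^\eps(A)=\frac{\lambda^3}2\int_0^\infty\!\!\int_M\e^{-\lambda z}|\bF|^2\,dx\,dz .
\end{equation}
So $I^\eps$ is a weighted Yang-Mills energy in dimension $n+1$. Its critical points satisfy $\lambda\,\iota_{\partial_z}\bF+d_\bA^*\bF=0$. Since $\lambda\,\iota_{\partial_z}\bF=\partial_tA$, the translates
\begin{equation}\label{eq:transl}
\bA_s(z,x)=\bA(z+\lambda s,x)
\end{equation}
solve the Yang-Mills flow $\partial_s\bA_s=-d_{\bA_s}^*\bF_s$ wherever they are smooth. Here $\bF_s$ is the curvature of $\bA_s$. This equation does not contain $\eps$.

\section{Statement of the main results}

Throughout, $(\rho,\nu)$ is $(0,1)$ or $(1,0)$. The initial connection is any $a\in L^2_\loc$ with $Y(a)<\infty$. If $\rho=1$ we also fix an $\ad P$-valued $1$-form $b\in L^2$ with $d_a^*b=0$ in distributions. By density we can pick smooth compactly supported forms $b^\eps$ such that
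\begin{equation}\label{eq:b}
b^\eps\to b\ \text{ in }L^2,\qquad \eps\|d_ab^\eps\|+\eps^2\|b^\eps\wedge b^\eps\|\to0 .
\end{equation}
If $\rho=0$ we set $b=b^\eps=0$. The admissible trajectories are
\[
U^\eps=\{A:\ A-a\in H^{1+\rho}_\loc([0,\infty);L^2),\ A(0)=a,\ \text{and }\partial_tA(0)=b^\eps\text{ if }\rho=1\}.
\]

\begin{definition}[Weak solutions]
A trajectory $A$ with $A-a\in H^1_\loc([0,\infty);L^2)$, $A(0)=a$, and $\sup_tY(A(t))<\infty$ is a \emph{weak solution} of \eqref{eq:YM} if
\begin{equation}\label{eq:weak}
\int_0^\infty\big\{-\rho(\partial_tA,\partial_t\varphi)+\nu(\partial_tA,\varphi)+(F_A,d_A\varphi)\big\}\,dt=0
\end{equation}
for all smooth time-dependent $\ad P$-valued $1$-forms $\varphi$ with compact support in $(0,\infty)\times M$. If $\rho=1$ we further require that $\partial_tA$ be weakly continuous in $L^2$, that $\partial_tA(0)=b$, and that $d_A^*\partial_tA=0$ in distributions.
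\end{definition}

\begin{theorem}[Global weak solutions]\label{thm:main}
Let $A^\eps$ minimize $I^\eps$ on $U^\eps$. Every sequence $\eps\to0$ has a subsequence along which
\[
A^\eps(t)-A(t)\weakly0\ \text{ in }L^2(M),\qquad F_{A^\eps}\weakly F_A\ \text{ in }L^2((0,T)\times M)
\]
for all $t,T>0$, where $A$ is a weak solution of \eqref{eq:YM}. For all $T>0$,
\begin{equation}\label{eq:ei}
\frac\rho2\|\partial_tA(T)\|^2+Y(A(T))+\nu\int_0^T\|\partial_tA\|^2\,dt\le\frac\rho2\|b\|^2+Y(a).
\end{equation}
If $M$ is closed, $A$ agrees with any smooth solution with the same data for as long as the latter exists.
\end{theorem}

We call $(t,x)$ a {\it regular point} of $A$ if there are a neighborhood $J\times U$ of it and a time-independent $g\in H^1(U;G)$ such that $g\cdot A$ is smooth on $J\times U$. The remaining points form a relatively closed set $\Sigma\subset(0,\infty)\times M$.

\begin{theorem}[Partial regularity of the flow]\label{thm:reg}
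Let $(\rho,\nu)=(0,1)$ and let $A$ be as in Theorem \ref{thm:main}. If $n\le3$, then $\Sigma$ is empty. If $n\ge4$, then
\[
\mathcal P^{n-2}\big(\Sigma\cap([\delta,T]\times M)\big)<\infty,\qquad
\mathcal H^{n-4}\big(\{x:(t,x)\in\Sigma\}\big)<\infty
\]
for all $0<\delta<T$ and all $t>0$. Here $\mathcal P^{n-2}$ is the parabolic Hausdorff measure.
\end{theorem}

We do not claim uniqueness past a singularity, nor partial regularity in the hyperbolic case. Theorem \ref{thm:main} is proved in Sections \ref{sec:min}--\ref{sec:conv}, and Theorem \ref{thm:reg} in Section \ref{sec:reg}. We always take $\eps$ small. Constants $C$ may depend on $M$, $G$, and the data, but never on $\eps$.

\section{Existence of minimizers}\label{sec:min}

We first show that on a small ball a connection is close to a pure gauge. The proof averages the classical radial gauge over its center.

\begin{lemma}[Poincar\'e inequality]\label{lem:P}
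Let $B\subset\R^m$ be a ball of radius $r$ and let $A,F_A\in L^2(B)$. There is $g\in H^1(B;G)$ with $\|g\cdot A\|_{L^2(B)}\le C(m)\,r\,\|F_A\|_{L^2(B)}$.
\end{lemma}

\begin{proof}
For $x,y\in B$ set $T_yf(x)=\int_0^1f(y+s(x-y))\,ds$. Changing variables in $x$ for $s\ge1/2$ and in $y$ for $s<1/2$ gives
\begin{equation}\label{eq:T}
\fint_B\|T_yf\|_{L^p(B)}^p\,dy\le2^m\|f\|_{L^p(B)}^p,\qquad p=1,2 .
\end{equation}
By dilation and mollification there are smooth $A_j$ with $A_j\to A$ in $L^2(B)$ and $dA_j\to dA$ in $L^1(B)$. Thus $F_{A_j}\to F_A$ in $L^1(B)$. By \eqref{eq:T} we find a subsequence and a point $y$ such that
\[
T_y|F_{A_j}|\to T_y|F_A|\ \text{ in }L^1(B),\qquad \|T_y|F_A|\|_{L^2(B)}^2\le2^{m+1}\|F_A\|^2_{L^2(B)} .
\]
Parallel transport along the rays from $y$ gives smooth maps $g_j$ with $\iota_{x-y}(g_j\cdot A_j)=0$. In this gauge
\[
(g_j\cdot A_j)(x)=\int_0^1s\,\iota_{x-y}F_{g_j\cdot A_j}(y+s(x-y))\,ds,
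\]
so $|g_j\cdot A_j|\le2r\,T_y|F_{A_j}|$. By \eqref{eq:dg} the forms $dg_j$ are equi-integrable. Along a subsequence, $g_j\to g$ almost everywhere and weakly in $W^{1,1}$, and hence $g_j\cdot A_j\weakly g\cdot A$ in $L^1$. Therefore $|g\cdot A|\le2r\,T_y|F_A|$. This gives the estimate, and $g\in H^1$ follows from \eqref{eq:dg}.
\end{proof}

\begin{proposition}[Weak continuity]\label{prop:weak}
Let $U\subset\R^m$ be open, $A_k\weakly A$ in $L^2(U)$, and let $F_{A_k}$ be bounded in $L^2(U)$.
\begin{enumerate}
\item[(i)] $F_{A_k}\weakly F_A$ in $L^2(U)$.
\item[(ii)] For every $\zeta\in C_c^\infty(U;\mathfrak g)$ there are a subsequence and $\zeta_k\in H^1(U;\mathfrak g)$ with $|\zeta_k|\le|\zeta|$ such that $\zeta_k\to\zeta$ and $\nabla_{A_k}\zeta_k\to\nabla_A\zeta$ strongly in $L^2(U)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a compact set $K\subset U$ and a small $r>0$. Cover $K$ by finitely many balls $U_i\subset U$ of radius $r$, with overlap bounded in terms of $m$. Take nonnegative $\chi_i\in C_c^\infty(U_i)$ with $\sum_i\chi_i=1$ on $K$. Lemma \ref{lem:P} provides $g_{ik}\in H^1(U_i;G)$ such that $A_{ik}=g_{ik}\cdot A_k$ satisfies
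\begin{equation}\label{eq:small}
\sum_i\|A_{ik}\|_{L^2(U_i)}^2\le Cr^2 .
\end{equation}
By \eqref{eq:dg}, along a subsequence $g_{ik}\to g_i$ weakly in $H^1$ and almost everywhere. Then $A_{ik}\weakly A_{i\infty}:=g_i\cdot A$, and \eqref{eq:small} holds for $k=\infty$ too.

(i) The forms $\omega_{ik}=g_{ik}^{-1}dg_{ik}$ converge weakly in $L^2$ to $\omega_i=g_i^{-1}dg_i$. They are flat, so
\[
\omega_{ik}\wedge\omega_{ik}=-d\omega_{ik}\to-d\omega_i=\omega_i\wedge\omega_i
\]
in distributions. By \eqref{eq:dg} we have $|A_k-\omega_{ik}|=|A_{ik}|$. Hence
\[
|A_k\wedge A_k-\omega_{ik}\wedge\omega_{ik}|\le C|A_{ik}|\,(|A_k|+|A_{ik}|),
\]
and likewise for the limits. For a test function $\psi=\sum_i\chi_i\psi$ supported in $K$, \eqref{eq:small} now gives
\[
\limsup_{k\to\infty}\Big|\int_U(A_k\wedge A_k-A\wedge A)\,\psi\Big|\le Cr\|\psi\|_{L^\infty}.
\]
The radius $r$ is arbitrary and the argument applies to any subsequence. So $A_k\wedge A_k\to A\wedge A$ in distributions, which proves (i).

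(ii) Let $K=\operatorname{supp}\zeta$ and $\zeta_k=\sum_i\Ad(g_{ik}^{-1}g_i)(\chi_i\zeta)$. Then $|\zeta_k|\le|\zeta|$ and $\zeta_k\to\zeta$ in $L^2$. By \eqref{eq:cov},
\[
\nabla_{A_k}\zeta_k=\sum_i\Ad(g_{ik}^{-1}g_i)\nabla_A(\chi_i\zeta)+\sum_i\Ad(g_{ik}^{-1})\big[A_{ik}-A_{i\infty},\Ad(g_i)\chi_i\zeta\big].
\]
The first sum tends to $\nabla_A\zeta$ in $L^2$ by dominated convergence. The second has $L^2$ norm at most $Cr\|\zeta\|_{L^\infty}$. A diagonal argument with $r\to0$ concludes the proof.
\end{proof}

By (i), $Y$ is sequentially lower semicontinuous under weak convergence in $L^2_\loc$.

\begin{proposition}[Existence of minimizers]\label{prop:min}
$I^\eps$ has a minimizer $A^\eps\in U^\eps$, and
\begin{equation}\label{eq:level}
\limsup_{\eps\to0}\eps I^\eps(A^\eps)\le Y(a).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:b}, the trajectory $a+tb^\eps$ satisfies
\[
\eps I^\eps(a+tb^\eps)=\frac12\int_0^\infty\e^{-s}\|F_a+\eps s\,d_ab^\eps+\eps^2s^2\,b^\eps\wedge b^\eps\|^2\,ds\to Y(a).
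\]
If $A_k$ is a minimizing sequence, then $A_k-a$ is bounded in $H^{1+\rho}(0,T;L^2)$ for every $T$. A subsequence converges weakly in these spaces, and thus weakly in $L^2$ at every time. The limit trajectory belongs to $U^\eps$. It is a minimizer by lower semicontinuity and Fatou's lemma.
\end{proof}

\section{Euler-Lagrange equations}

In this section and the next, $A=A^\eps$ denotes a minimizer.

\begin{lemma}[Outer variations]\label{lem:EL}
Let $\varphi\in H^1\cap L^\infty$ be a time-dependent $\ad P$-valued $1$-form with compact support in $(0,\infty)\times M$ and $\partial_t^2\varphi\in L^2$. Then
\begin{equation}\label{eq:EL}
\int_0^\infty\big\{\rho(\partial_t^2A,(1+\eps\partial_t)^2\varphi)+\nu(\partial_tA,(1+\eps\partial_t)\varphi)+(F_A,d_A\varphi)\big\}\,dt=0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi=\e^{t/\eps}\varphi$. Each term of $F_{A+\sigma\psi}=F_A+\sigma d_A\psi+\sigma^2\psi\wedge\psi$ is in $L^2$ on bounded time intervals. So $I^\eps(A+\sigma\psi)$ is a polynomial in $\sigma$, and its derivative vanishes at $\sigma=0$.
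\end{proof}

\begin{lemma}[Gauge variations]\label{lem:gauge}
Let $\rho=1$, let $\zeta$ be a smooth compactly supported section of $\ad P$, and set $\Gamma=(\partial_tA,d_A\zeta)$. Then $\Gamma'=(\partial_t^2A,d_A\zeta)$ and, in distributions on $(0,\infty)$,
\[
(1-\eps\partial_t)\Gamma'=-2\eps\,(\partial_t^2A,[\partial_tA,\zeta]).
\]
\end{lemma}

\begin{proof}
The first identity holds because $(v,[v,\zeta])=0$ for all $v$. Given $\theta\in C_c^\infty(0,\infty)$, let $\xi(t)=\zeta\int_0^t\e^{s/\eps}\theta(s)\,ds$. The trajectories $t\mapsto\exp(-\sigma\xi(t))\cdot A(t)$ are admissible, and their derivative at $\sigma=0$ is $d_A\xi$. They leave $Y$ unchanged, and they change the inertial term only on a bounded time interval. Minimality yields
\begin{align*}
0&=\int_0^\infty\e^{-t/\eps}(\partial_t^2A,\partial_t^2d_A\xi)\,dt\\
&=\int_0^\infty\e^{-t/\eps}\big(\partial_t^2A,\,d_A\partial_t^2\xi+2[\partial_tA,\partial_t\xi]\big)\,dt .
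\end{align*}
Inserting $\partial_t\xi=\e^{t/\eps}\theta\zeta$ gives the claim.
\end{proof}

For the flow we need all variations of \eqref{eq:cyl}, including those that leave the temporal gauge. We use the metric from \eqref{eq:cyl} and write
\[
E=\partial_tA=\lambda\,\iota_{\partial_z}\bF,\qquad Q(X,X')=\langle\iota_X\bF,\iota_{X'}\bF\rangle,
\]
so that $\operatorname{tr}Q=2|\bF|^2$.

\begin{lemma}[Space-time variations]\label{lem:st}
Let $\rho=0$. For all $\ad P$-valued $1$-forms $\varphi\in H^1\cap L^\infty$ and all smooth vector fields $X$ on $(0,\infty)\times M$, both with compact support,
\begin{align}
&\int\e^{-\lambda z}\langle\bF,d_\bA\varphi\rangle\,dx\,dz=0,\label{eq:outer}\\
&\int\big\{|\bF|^2\div X-2\,Q:\nabla X-2\langle E,\iota_X\bF\rangle\big\}\,dx\,dz=0 .\label{eq:inner}
\end{align}
\end{lemma}

\begin{proof}
Let $U$ be a coordinate ball and $t_0>0$. Let $\bB$ be an $L^2_\loc$ connection over $(0,\infty)\times M$ with $L^2_\loc$ curvature, equal to $\bA$ outside a compact subset of $(t_0,\infty)\times U$. We claim that
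\begin{equation}\label{eq:locmin}
\int\e^{-\lambda z}|\bF|^2\le\int\e^{-\lambda z}|F_\bB|^2 .
\end{equation}
Let $\bB_j$ be mollifications of $\bB$ in the chart. They converge in $L^2_\loc$, and their curvatures converge in $L^1_\loc$. Solve $\partial_tg_j=g_j\,\iota_{\partial_t}\bB_j$ with $g_j={\rm Id}$ for $t\le t_0$. Then $g_j={\rm Id}$ for $x$ outside a fixed compact subset of $U$. Moreover, $g_j\cdot\bB_j$ is temporal and
\[
(g_j\cdot\bB_j)(t)=\bB_j(t_0)+\int_{t_0}^t\Ad(g_j)\,\iota_{\partial_t}F_{\bB_j}\,dt' .
\]
By \eqref{eq:dg} the $dg_j$ are locally equi-integrable. As in Lemma \ref{lem:P}, a subsequence of $g_j$ converges to some $g$, and
\[
(g\cdot\bB)(t)=A(t_0)+\int_{t_0}^t\Ad(g)\,\iota_{\partial_t}F_\bB\,dt'.
\]
Hence $g\in H^1_\loc$ and $g\cdot\bB\in U^\eps$. Now \eqref{eq:locmin} follows from \eqref{eq:cov}, \eqref{eq:cyl}, and minimality.

By linearity we may assume that $\varphi$ and $X$ are supported in one chart. The choice $\bB=\bA+\sigma\varphi$ gives \eqref{eq:outer}. Next let $\bB$ be the pull-back of $\bA$ under the flow of $\tilde X=\e^{\lambda z}X$. Changing variables and differentiating, we get
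\[
\int\big\{2\e^{-\lambda z}Q:\nabla\tilde X-|\bF|^2\div(\e^{-\lambda z}\tilde X)\big\}=0,
\]
which is \eqref{eq:inner}.
\end{proof}

\section{A-priori estimates}

We begin with the energy. Following \cite{ST} we reparametrize time, and we do so with the weight $\eta$ used in \cite[Section 6]{OSS}. Write $Y(t)=Y(A(t))$ and
\[
\bar Y(T)=\int_0^\infty s\,\e^{-s}\,Y(T+\eps s)\,ds,\qquad\vartheta(s)=1-(1+s)\e^{-s}.
\]

\begin{proposition}[Energy estimate]\label{prop:en}
For all $T>0$,
\begin{equation}\label{eq:en}
\begin{split}
\frac\rho2\|\partial_tA(T)\|^2+\bar Y(T)&+\int_0^T\vartheta(t/\eps)\big\{2\eps\rho\|\partial_t^2A\|^2+\nu\|\partial_tA\|^2\big\}\,dt\\
&\le\frac\rho2\|b^\eps\|^2+\bar Y(0),
\end{split}
\end{equation}
and $\limsup_{\eps\to0}\bar Y(0)\le Y(a)$. Moreover, for every interval $J$,
\begin{equation}\label{eq:bds}
\rho\sup_t\|\partial_tA\|^2+\int_0^\infty\big\{\eps\rho\|\partial_t^2A\|^2+\nu\|\partial_tA\|^2\big\}\,dt\le C,\qquad\int_JY\,dt\le C(|J|+\eps).
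\end{equation}
\end{proposition}

\begin{proof}
Let $L=L_2+L_1+L_0$, where $L_2=\frac\rho2\|\partial_t^2A\|^2$, $L_1=\frac\nu{2\eps}\|\partial_tA\|^2$, and $L_0=\eps^{-2}Y$. Set $\eta(t)=\e^{\min\{t,T\}/\eps}-1$ and $\gamma(t)=\int_0^t\eta$. For small $\sigma>0$ the map $\psi(t)=t-\sigma\gamma(t)$ is bi-Lipschitz and $A\circ\psi\in U^\eps$. Let $t_\sigma=\psi^{-1}(t)\ge t$. Then $I^\eps(A\circ\psi)=\int_0^\infty\e^{-t_\sigma/\eps}L^\sigma\,dt$, where
\[
L^\sigma=\frac1{\psi'}\Big\{\frac\rho2\|(\psi')^2\partial_t^2A+\psi''\partial_tA\|^2+(\psi')^2L_1+L_0\Big\}
\]
and $\psi',\psi''$ are evaluated at $t_\sigma$. By minimality,
\[
\int_0^\infty\frac{\e^{-t/\eps}-\e^{-t_\sigma/\eps}}\sigma\,L\,dt\le\int_0^\infty\e^{-t_\sigma/\eps}\,\frac{L^\sigma-L}\sigma\,dt .
\]
Let $\sigma\to0$, using Fatou's lemma on the left and dominated convergence on the right. We obtain
\[
\int_0^\infty\e^{-t/\eps}\frac\gamma\eps L\,dt\le\int_0^\infty\e^{-t/\eps}\big\{\eta(L_0-L_1-3L_2)-\rho\eta'(\partial_t^2A,\partial_tA)\big\}\,dt .
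\]
In particular $\bar Y(0)<\infty$, as $\gamma$ grows linearly. Now multiply by $\eps$. With $k(t)=\eps^{-2}t_+\e^{-t/\eps}$ one computes
\[
\eps\,\e^{-t/\eps}\eta'=1_{(0,T)},\qquad\eps^{-1}\e^{-t/\eps}(\eta-\gamma/\eps)=k(t)-k(t-T).
\]
On $(0,T)$ one also has $\e^{-t/\eps}\eta\ge\e^{-t/\eps}\gamma/\eps=\vartheta(t/\eps)$. This proves \eqref{eq:en}.

Let $S\ge1$. Since $s\le2(s-S)$ for $s\ge2S$, we get from \eqref{eq:en} with $T=\eps S$ that
\begin{equation}\label{eq:Y0}
\bar Y(0)\le\int_0^\infty\min\{s,2S\}\,\e^{-s}Y(\eps s)\,ds+2\e^{-S}\big(\|b^\eps\|^2+\bar Y(0)\big).
\end{equation}
For $S=1$, this and \eqref{eq:level} give $\bar Y(0)\le C$. The bounds \eqref{eq:bds} follow from \eqref{eq:en}, except for the integrals over $(0,\eps)$, which are controlled by \eqref{eq:level}.

By \eqref{eq:bds}, $\|A(\eps s)-a\|\to0$ for each $s$, so $\liminf_{\eps\to0}Y(\eps s)\ge Y(a)$. Write $\min\{s,2S\}=2S-(2S-s)_+$. We apply \eqref{eq:level} to the first term and Fatou's lemma to the second. This shows that the integral in \eqref{eq:Y0} has upper limit at most $Y(a)$. Finally let $S\to\infty$.
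\end{proof}

As in \cite{OSS}, further estimates come from inverting $1-\eps\partial_t$ with an exponential kernel.

\begin{proposition}[Dual estimates]\label{prop:dual}
Let $\rho=1$. For every smooth $1$-form $\varphi$ and every section $\zeta\in H^1\cap L^\infty$, both with compact support in $M$,
\begin{align}
|(\partial_t^2A(t),\varphi)|&\le C_\varphi(1+t),\label{eq:dual}\\
|(\partial_tA(t),d_{A(t)}\zeta)-(b^\eps,d_a\zeta)|&\le C\sqrt{\eps t}\,\|\zeta\|_{L^\infty}.\label{eq:gauss}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:EL}, the function $y=(\partial_t^2A,\varphi)\in L^2(0,\infty)$ solves $(1-\eps\partial_t)^2y=-(F_A,d_A\varphi)$. We have $\|d_{A(t)}\varphi\|\le C_\varphi(1+t)$, and nonzero solutions of the homogeneous equation grow exponentially. Hence
\[
y(t)=-\int_0^\infty s\,\e^{-s}(F_A,d_A\varphi)(t+\eps s)\,ds,
\]
and \eqref{eq:dual} follows from $\bar Y\le C$.

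For smooth $\zeta$, Lemma \ref{lem:gauge} gives in the same way $\Gamma'(t)=\int_0^\infty\e^{-s}q(t+\eps s)\,ds$, where $q=-2\eps(\partial_t^2A,[\partial_tA,\zeta])$. By \eqref{eq:bds},
\[
\|\Gamma'\|_{L^2(0,\infty)}\le\|q\|_{L^2(0,\infty)}\le C\sqrt\eps\,\|\zeta\|_{L^\infty}.
\]
This is \eqref{eq:gauss} for smooth $\zeta$. The general case follows by mollification.
\end{proof}

Now let $\rho=0$ and $m=n+1$. Fix $r_0\le1$ below the injectivity radius of $M$. For $p\in[-1,1]\times M$, let $d_p$ be the distance from $p$ in $\R\times M$. Let $\chi_p=\chi(d_p)$, where $\chi$ is a fixed smooth cut-off with $\chi=1$ on $[0,r_0/2]$ and $\chi=0$ on $[r_0,\infty)$. With the translates \eqref{eq:transl} we define
\[
\Theta(s_0,p,r)=r^{4-m}\int\chi_p^2\,\e^{-d_p^2/4r^2}\,|\bF_{s_0-r^2}|^2\,dx\,dz .
\]
The computation of \cite{ChenShen,Hamilton} can be carried out for these possibly singular translates.

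\begin{proposition}[Monotonicity]\label{prop:mon}
If $0<r\le R\le1$ and $s_0-R^2>2\sqrt\eps$, then
\[
\Theta(s_0,p,r)\le C\,\Theta(s_0,p,R)+CR^2,\qquad\Theta(s_0,p,R)\le CR^{4-m}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:bds}, for $s>2\sqrt\eps$,
\begin{equation}\label{eq:locen}
\int_{B_{r_0}(p)}|\bF_s|^2\le\frac1{\sqrt\eps}\int_{s-2\sqrt\eps}^{s+2\sqrt\eps}\big(2Y+\eps\|\partial_tA\|^2\big)\,dt\le C .
\end{equation}
This gives the second bound.

Put $\tau=s_0-s$, $\Phi=\chi_p^2\,\tau^{2-m/2}\e^{-d_p^2/4\tau}$, and $f(s)=\int\Phi|\bF_s|^2$. Moving the translation onto $\Phi$ shows that $f$ is smooth, with $f'=\int(\partial_s\Phi-\lambda\partial_z\Phi)|\bF_s|^2$. Identity \eqref{eq:inner} is invariant under translations in $z$. We add it to $f'$ with $X=\lambda\Phi\,\partial_z+\nabla\Phi$ and drop the index $s$:
\begin{align*}
f'&=\int\big\{|\bF|^2(\partial_s+\Delta)\Phi-2\,Q:\nabla^2\Phi-4\langle E,\iota_{\nabla\Phi}\bF\rangle-2\Phi|E|^2\big\}\\
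&\le\int_{\{\Phi>0\}}\big\{|\bF|^2(\partial_s+\Delta)\Phi-2\Phi\,Q:\nabla^2\log\Phi\big\}.
\end{align*}
In flat space without cut-off we would have $(\partial_s+\Delta)\Phi=-2\Phi/\tau$ and $\nabla^2\log\Phi=-{\rm Id}/2\tau$. The last integrand would then vanish, since $\operatorname{tr}Q=2|\bF|^2$. In general $|\nabla^2d_p^2-2\,{\rm Id}|\le Cd_p^2$, and the coefficients containing derivatives of $\chi_p$ are bounded uniformly in $\tau\le1$. So the integrand is at most $C(1+\Phi\,d_p^2/\tau)|\bF|^2$.

By distinguishing whether $d_p^2/\tau$ exceeds $8m|\log\tau|$, we find $\Phi\,d_p^2/\tau\le C|\log\tau|\Phi+C$. Together with \eqref{eq:locen} this yields $f'\le C|\log\tau|f+C$. Gronwall's lemma completes the proof.
\end{proof}

\section{Convergence}\label{sec:conv}

We now prove Theorem \ref{thm:main}. By \eqref{eq:bds} there is a subsequence along which $A^\eps-a\weakly A-a$ in $H^1(0,T;L^2)$ for all $T$, and hence in $L^2$ at every time. Both $F_{A^\eps}$ and $\partial_tA^\eps$ are bounded in $L^2((0,T)\times M)$. Thus Proposition \ref{prop:weak} applies to the space-time connections $\bA^\eps$ in local coordinates $(t,x)$. Part (i) gives $F_{A^\eps}\weakly F_A$.

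If $\rho=1$, then \eqref{eq:bds} and \eqref{eq:dual} show that $\partial_tA^\eps(t)\weakly\partial_tA(t)$ for all $t$. They also show that $\partial_tA$ is weakly continuous, with $\partial_tA(0)=b$. In both cases $A^\eps(T+\eps s)\weakly A(T)$ for each $s$, so Fatou's lemma gives $Y(A(T))\le\liminf\bar Y(T)$. Hence \eqref{eq:ei} follows from Proposition \ref{prop:en}.

\subsection*{The equation}
It suffices to prove \eqref{eq:weak} for $\varphi$ supported in one chart. Apply Proposition \ref{prop:weak}(ii) to the components of $\varphi$. As $\bA^\eps$ is temporal, we obtain along a subsequence uniformly bounded forms $\varphi^\eps\in H^1$, supported in $\operatorname{supp}\varphi$, with
\begin{equation}\label{eq:rec}
\varphi^\eps\to\varphi,\qquad\partial_t\varphi^\eps\to\partial_t\varphi,\qquad d_{A^\eps}\varphi^\eps\to d_A\varphi\qquad\text{in }L^2 .
\end{equation}
We mollify $\varphi^\eps$ in time at scale $\eps$. By \eqref{eq:bds}, $\|A^\eps(t)-A^\eps(s)\|\le C\sqrt\eps$ for $|t-s|\le\eps$. So the mollification commutes with $d_{A^\eps}$ up to an error $C\sqrt\eps\|\varphi^\eps\|_{L^\infty}$ in $L^2$. Thus \eqref{eq:rec} persists, and in addition $\eps\partial_t^2\varphi^\eps$ is bounded in $L^2$. By \eqref{eq:EL} and \eqref{eq:bds},
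\[
\int_0^\infty\big\{-\rho(\partial_tA^\eps,\partial_t\varphi^\eps)+\nu(\partial_tA^\eps,\varphi^\eps)+(F_{A^\eps},d_{A^\eps}\varphi^\eps)\big\}\,dt=O(\sqrt\eps).
\]
Each term pairs a weakly convergent sequence with a strongly convergent one. This proves \eqref{eq:weak}.

\subsection*{The Gauss law}
Let $\rho=1$, and let $\zeta$ be a smooth section with compact support in a space-time chart. Take $\zeta^\eps$ from Proposition \ref{prop:weak}(ii). These sections are bounded in $H^1\cap L^\infty$, so $d_a\zeta^\eps\weakly d_a\zeta$ in $L^2$. Using \eqref{eq:gauss} with $\zeta^\eps(t)$ and integrating in time, we get
\begin{align*}
\int_0^\infty(\partial_tA,d_A\zeta)\,dt&=\lim\int_0^\infty(\partial_tA^\eps,d_{A^\eps}\zeta^\eps)\,dt\\
&=\lim\int_0^\infty(b^\eps,d_a\zeta^\eps)\,dt=\int_0^\infty(b,d_a\zeta)\,dt=0 .
\end{align*}

\subsection*{Agreement with smooth solutions}
We use the energy inequality, as in \cite{StruweU} for wave maps. Let $M$ be closed and let $\tilde A$ be a smooth solution on $[0,T_0]$ with the same data. Write $E,F$ and $\tilde E,\tilde F$ for the time derivatives and curvatures of $A$ and $\tilde A$, and put $W=A-\tilde A$. Since $F=\tilde F+d_{\tilde A}W+W\wedge W$, the function $(F,\tilde F)$ is absolutely continuous, with derivative
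\[
(E,d_{\tilde A}^*\tilde F)+([W\wedge E],\tilde F)+(F,d_{\tilde A}\tilde E).
\]
We combine this with the equation for $\tilde A$ and with \eqref{eq:weak} tested by $\tilde E$. This gives
\[
\frac d{dt}\big\{\rho(E,\tilde E)+(F,\tilde F)\big\}+2\nu(E,\tilde E)=([W\wedge\partial_tW],\tilde F)-(F-\tilde F,[W\wedge\tilde E]).
\]
Integrate, and subtract the result from the sum of \eqref{eq:ei} and the energy identity for $\tilde A$. For $T\le T_0$ we obtain
\begin{align*}
\frac\rho2\|\partial_tW(T)\|^2&+\frac12\|(F-\tilde F)(T)\|^2+\nu\int_0^T\|\partial_tW\|^2\,dt\\
&\le C_{\tilde A}\int_0^T\|W\|\big(\|\partial_tW\|+\|F-\tilde F\|\big)\,dt .
\end{align*}
After adding $\frac12\|W(T)\|^2=\int_0^T(W,\partial_tW)\,dt$, Young's inequality and Gronwall's lemma give $W=0$. Theorem \ref{thm:main} is proved.

\section{Partial regularity}\label{sec:reg}

We first show that a static weak solution with small scaled energy is smooth. The gauge is found by minimization and is then treated like a minimizing harmonic map, by a hybrid inequality in the manner of \cite{HKL}.

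\begin{proposition}[Small-energy regularity]\label{prop:ell}
For $m\ge3$ there is $\eta_0=\eta_0(m,G)>0$ with the following property. Let $A$ and $F=F_A$ belong to $L^2(B_1)$, where $B_1\subset\R^m$, and assume
\[
\beta(x,r):=r^{4-m}\int_{B_r(x)}|F|^2\le\eta_0\qquad\text{whenever }B_r(x)\subset B_1 .
\]
Let $K$ be a smooth field of endomorphisms of $\Lambda^2\R^m$ with $|K|^2\le\eta_0$, and assume
\begin{equation}\label{eq:K}
\int\langle F+KF,d_A\varphi\rangle=0\qquad\text{for all compactly supported }\varphi\in H^1\cap L^\infty .
\end{equation}
Then $g\cdot A$ is smooth near $0$ for some $g\in H^1(B_1;G)$.
\end{proposition}

\begin{proof}
In this proof, constants depend only on $m$, $G$, and the indicated parameters. By the direct method, $\|g\cdot A\|_{L^2(B_1)}$ has a minimizer $g\in H^1(B_1;G)$. The hypotheses are gauge invariant, so we may assume that $g={\rm Id}$. The first variation gives $d^*A=0$, and Lemma \ref{lem:P} gives $\|A\|_{L^2(B_1)}^2\le C\eta_0$. Set $\alpha(x,r)=r^{2-m}\int_{B_r(x)}|A|^2$.

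\emph{Step 1: a hybrid inequality.} We claim that for each $\delta>0$,
\begin{equation}\label{eq:hyb}
\alpha(x,r/2)\le\delta\,\alpha(x,r)+C_\delta\Big(r\fint_{B_r(x)}|A|\Big)^2+C_\delta\,\beta(x,r),
\end{equation}
provided $\alpha(x,r)+\beta(x,r)$ is small in terms of $\delta$.

We use the following consequence of Luckhaus' lemma \cite[Section 2.7, Corollary 1]{Simon}. Let $\delta'>0$, and let $h\in H^1(B_1;G)$ have mean $\bar h$ and energy that is small in terms of $\delta'$. Then there are $\sigma\in(3/4,1)$ and $w\in H^1(B_\sigma;G)$ with $w=h$ on $\partial B_\sigma$ and
\[
\int_{B_\sigma}|dw|^2\le\delta'\int_{B_1}|dh|^2+C_{\delta'}\int_{B_1}|h-\bar h|^2 .
\]
By the inequalities of Ehrling and Poincar\'e, the right-hand side is at most $2\delta'\|dh\|_{L^2}^2+C_{\delta'}\|dh\|^2_{L^1}$.

Rescale $B_r(x)$ to $B_1$ and let $h$ be the gauge of Lemma \ref{lem:P}. Then $\|h\cdot A\|_{L^2}^2\le C\beta$ and $|dh|\le|A|+|h\cdot A|$. Compare ${\rm Id}$ with the map that equals $w^{-1}h$ in $B_\sigma$ and ${\rm Id}$ elsewhere. Minimality gives
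\[
\int_{B_\sigma}|A|^2\le\int_{B_\sigma}|w^{-1}\cdot(h\cdot A)|^2\le2\int_{B_\sigma}|dw|^2+C\beta,
\]
and \eqref{eq:hyb} follows.

\emph{Step 2: smallness at all scales.} We again rescale a ball to $B_1$ and omit its center. Since $d^*A=0$, we have $-\Delta A=d^*(F-A\wedge A)$. So $A$ is the sum of a harmonic form and a Newtonian potential whose $L^1(B_1)$ norm is at most $C(\alpha(1)+\beta(1)^{1/2})$. For $r\le1$ it follows that
\[
r\fint_{B_r}|A|\le Cr\,\alpha(1)^{1/2}+Cr^{1-m}\big(\alpha(1)+\beta(1)^{1/2}\big).
\]
Let $\theta=2^{-j}$. If $\alpha(1)+\beta(1)$ is small in terms of $\theta$, we can apply \eqref{eq:hyb} with $\delta=1/8$ at the radii $1,1/2,\dots,2\theta$. This yields
\[
\alpha(\theta)\le C_1\theta^2\alpha(1)+C_\theta\big(\alpha(1)^2+\beta(1)\big),
\]
with $C_1$ independent of $\theta$. Fix $\theta$ with $C_1\theta^2\le1/4$. Then $\alpha(x,\theta r)\le\frac12\alpha(x,r)+C\eta_0$ whenever $\alpha(x,r)$ and $\eta_0$ lie below a fixed threshold. Starting from $r=1/2$, induction gives
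\[
\alpha(x,r)\le C\eta_0\qquad\text{for }x\in B_{1/2},\ r\le1/2 .
\]

\emph{Step 3: higher integrability.} Fix $B=B_{2R}(x_0)\subset B_{1/2}$. Let $\psi$ be the square root of the uncentered maximal function of $1_B|F|^2$. For $B_r(x)\subset B$ we have $r^{-2}\beta(x,r)\le C\eta_0^{1/2}\fint_{B_r(x)}\psi$. Kolmogorov's inequality gives
\[
\Big(\fint_B\psi^{3/2}\Big)^{2/3}\le C\Big(\fint_B|F|^2\Big)^{1/2}\le C\eta_0^{1/2}R^{-2}.
\]
For a small fixed $\delta$, \eqref{eq:hyb} is therefore a reverse H\"older inequality for $|A|$ on all balls in $B$, with source term $\eta_0^{1/2}\psi$. Gehring's lemma \cite[Chapter V, Proposition 1.1]{Giaquinta} gives an exponent $p=p(m,G)\in(2,3)$ with
\[
R^2\Big(\fint_{B_R(x_0)}|A|^p\Big)^{2/p}\le C\eta_0 .
\]
The Fefferman-Phong inequality \cite{Fefferman} states that, for $V\ge0$ and $1<s\le m/2$,
\[
\int V|v|^2\le C_s\,\sup_{x,R}R^2\Big(\fint_{B_R(x)}V^s\Big)^{1/s}\int|\nabla v|^2 .
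\]
With $V=1_{B_{1/8}}|A|^2$ and $s=p/2$ we conclude that
\begin{equation}\label{eq:FP}
\int_{B_{1/8}}|A|^2|v|^2\le C\eta_0\int_{\R^m}|\nabla v|^2\qquad\text{for all }v\in\dot H^1(\R^m).
\end{equation}

\emph{Step 4: $A\in H^1_\loc(B_{1/8})$.} On matrix-valued forms of all degrees, $D=d+d^*$ is an isometric isomorphism $\dot H^1\to L^2$ and $L^2\to\dot H^{-1}$. By \eqref{eq:FP} and duality, the operator $Sv=1_{B_{1/8}}A\wedge v$ has norm at most $1/2$ between the same spaces. For $\chi\in C_c^\infty(B_{1/8})$, the form
\[
f=(D+S)(\chi A)=\chi F+d\chi\wedge A-\iota_{\nabla\chi}A
\]
lies in $L^2$. It has compact support and $m\ge3$, so it also lies in $\dot H^{-1}$. The series $\sum_j(-D^{-1}S)^jD^{-1}f$ therefore converges both in $L^2$ and in $\dot H^1$. Its sum is $\chi A$.

\emph{Step 5: smoothness.} By \eqref{eq:FP}, equation \eqref{eq:K} extends to all $\varphi\in H^1_0(B_{1/8})$. Set $\Xi(x,r)=\alpha(x,r)+r^{4-m}\int_{B_r(x)}|\nabla A|^2$, and let $B_{2r}(x)\Subset B_{1/8}$. Applying \eqref{eq:FP} to a cut-off of $A$ gives
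\[
r^{4-m}\int_{B_r(x)}|A|^4\le C\eta_0\,\Xi(x,2r),\qquad\text{and so}\qquad\beta(x,r)\le C\,\Xi(x,2r).
\]
Let $v\in H_0^1(B_r(x))$ be such that $A-v$ is harmonic in $B_r(x)$. By $d^*A=0$, \eqref{eq:K}, and \eqref{eq:FP}, with all norms taken on $B_r(x)$,
\[
\|\nabla v\|_{L^2}^2=\int\langle F-A\wedge A,dv\rangle\le C\big(\eta_0^{1/2}\|F\|_{L^2}+\|A\|_{L^4}^2\big)\|\nabla v\|_{L^2}.
\]
Poincar\'e's inequality for $v$ and the mean value inequality for $A-v$ now give
\[
\Xi(x,\theta r)\le C(\theta^2+\eta_0\theta^{2-m})\,\Xi(x,2r)\qquad\text{for all }\theta\in(0,1).
\]
Choose first $\theta$ and then $\eta_0$ small. Iteration gives $\Xi(x,r)\le C_Ar^{2-1/m}$ for $x$ near $0$. In particular $\int_{B_r(x)}|\nabla A|^2\le C_Ar^{m-\kappa}$ with $\kappa=2+1/m$. By Adams' embedding \cite{Adams}, $A\in L^q$ near $0$ for $q=2\kappa/(\kappa-2)=4m+2$.

Since $d^*A=0$, \eqref{eq:K} is a strongly elliptic system for $A$ with smooth coefficients. Its right-hand side has the form $\div f_1+f_2$, where $|f_1|\le C|A|^2$ and $|f_2|\le C|A|(|\nabla A|+|A|^2)$. If $\nabla A\in L^s_\loc$ with $2\le s<q/2$, the $L^p$ theory lowers $1/s$ by $1/m-1/q$, until $s=q/2>m$ is reached. So $A$ is H\"older continuous near $0$, and it is smooth there by the usual bootstrap.
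\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $m=n+1$. Along a further subsequence, the measures $(|F_{A^\eps}|^2+\eps|\partial_tA^\eps|^2)\,dx\,dt$ converge weakly-$*$ to a measure $\mu$. By \eqref{eq:bds},
\begin{equation}\label{eq:mu}
\mu(J\times M)\le C|J|\qquad\text{for every open interval }J .
\end{equation}
Write $Z_\ell(t,x)=(t-\ell^2,t+\ell^2)\times B_\ell(x)$ and fix $\delta\in(0,1)$. We show that there are $\kappa,\ell_0>0$, depending on $\delta$, such that a point $(t_0,x_0)$ with $t_0\ge\delta$ is regular if
\begin{equation}\label{eq:crit}
\mu(Z_\ell(t_0,x_0))<\kappa\,\ell^{n-2}\qquad\text{for some }\ell\le\ell_0 .
\end{equation}
Below, $\bF_s$ and $\Theta$ refer to the translates of $\bA^\eps$.

\emph{Step 1: smallness at all scales.} By Proposition \ref{prop:mon} there is $\Lambda=\Lambda(\delta)$ with $\Theta(s_0,p,r)\le\Lambda$ for $s_0\ge\delta/2$, $r\le\sqrt\delta/2$, and small $\eps$. Let $\ell_0\le\frac14\min\{r_0,\sqrt\delta\}$ and $L\ge1$, and put $R=\ell/(4L)$ and $p_0=(0,x_0)$. The point $(z,x)$ at time $s$ corresponds to $t=s+\sqrt\eps z$. So \eqref{eq:crit} implies, for small $\eps$,
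\[
\int_{t_0-3R^2}^{t_0-2R^2}\int_{B_{\ell/2}(p_0)}|\bF_s|^2\,ds\le\kappa\,\ell^{m-2}.
\]
Pick $s_1$ in this time interval at which the inner integral is at most $\kappa\ell^{m-2}R^{-2}$.

Let $|s_0-t_0|\le R^2$ and $p\in B_R(p_0)$. Then $R'=\sqrt{s_0-s_1}$ lies in $[R,2R]$. Outside $B_{\ell/2}(p_0)$ we have $d_p\ge LR$, so that $\e^{-d_p^2/4R'^2}\le\e^{-L^2/32}\e^{-d_p^2/8R'^2}$ there. Hence
\begin{align*}
\Theta(s_0,p,R')&\le C\kappa L^{m-2}+C\e^{-L^2/32}\,\Theta(s_1+2R'^2,p,\sqrt2R')\\
&\le C\kappa L^{m-2}+C\Lambda\e^{-L^2/32}.
\end{align*}
Given $\eta_1>0$, choose $L$ large, and then $\kappa$ and $\ell_0$ small. Proposition \ref{prop:mon} with $s_0=s+r^2$ gives
\begin{equation}\label{eq:morrey}
r^{4-m}\int_{B_r(p)}|\bF_s|^2\le\eta_1\qquad\text{for }|s-t_0|\le R^2/2,\ p\in B_R(p_0),\ r\le R/2 .
\end{equation}

\emph{Step 2: smoothness for fixed $\eps$.} Fix such $s$ and $p$, take normal coordinates at $p$, and dilate a small ball to $B_1$. After division by a constant, \eqref{eq:outer} takes the form \eqref{eq:K}. The field $K$ is as small as we wish if the ball is small enough in terms of $\eps$. So Proposition \ref{prop:ell} applies once $\eta_1$ is small, and this threshold does not depend on $\eps$. Thus $\bA^\eps$ is smooth in local gauges throughout the region concerned. These gauges can be taken temporal. In them, \eqref{eq:transl} is a smooth solution of the Yang-Mills flow.

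\emph{Step 3: uniform bounds.} The gauge-invariant function $|\bF_s|^2$ is now smooth on the closure of $\mathcal C=(t_0-R^2/4,t_0+R^2/4)\times B_{R/2}(p_0)$. It obeys the Bochner inequality
\[
(\partial_s-\Delta)|\bF_s|^2\le C(1+|\bF_s|)|\bF_s|^2,
\]
see \cite{ChenShen}. Let $\varrho$ be the parabolic distance to the parabolic boundary of $\mathcal C$. Suppose that the maximum of $\varrho^2|\bF_s|$ exceeds $4$, and let $(s,p)$ be a maximum point. With $r=|\bF_s(p)|^{-1/2}$ we then have $|\bF|\le4r^{-2}$ on $(s-r^2,s]\times B_r(p)$. The parabolic mean value inequality and \eqref{eq:morrey} give $r^{-4}\le C\eta_1r^{-4}$, which is false for small $\eta_1$.

So $|\bF_s|\le4\varrho^{-2}$ on $\mathcal C$. For smooth Yang-Mills flows, a curvature bound on a cylinder implies interior bounds on all covariant derivatives of the curvature \cite{Weinkove}. The proof uses only gauge-invariant differential inequalities, so it applies here. Time derivatives are controlled through $\partial_s\bA_s=-d_{\bA_s}^*\bF_s$. Now restrict to $z=0$, where $s=t$. We find that all covariant derivatives of $F_{A^\eps}$ and $\partial_tA^\eps$ in the variables $(t,x)$ are bounded uniformly in $\eps$, on a fixed coordinate ball around $(t_0,x_0)$.

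\emph{Step 4: passage to the limit.} By \eqref{eq:dg}, the transition maps between local smooth gauges are smooth. They define a smooth bundle with connection over the ball, which we trivialize by radial parallel transport. In this gauge, the derivatives of the connection form are controlled by the covariant derivatives of the curvature. So there are maps $g^\eps$ such that $g^\eps\cdot\bA^\eps$ is bounded in $C^j$ for every $j$.

By \eqref{eq:dg}, the maps $g^\eps$ are bounded in $H^1$. If $g$ is a weak limit point, then $g\cdot\bA$ is smooth. On a smaller product neighborhood, a further smooth gauge change makes it temporal. As $\bA$ is temporal too, \eqref{eq:dg} shows that the composed gauge does not depend on $t$. Hence $(t_0,x_0)$ is regular.

\emph{Step 5: size of $\Sigma$.} Every $(t,x)\in\Sigma$ with $t\ge\delta$ satisfies $\mu(Z_\ell(t,x))\ge\kappa\ell^{n-2}$ for all $\ell\le\ell_0$. By \eqref{eq:mu}, a disjoint family of cylinders $Z_\ell$ centered in $\Sigma\cap([\delta,T]\times M)$ has at most $C(T+1)\kappa^{-1}\ell^{2-n}$ members. If all centers lie in one time slice, it has at most $C\kappa^{-1}\ell^{4-n}$ members. For a maximal family, the cylinders $Z_{2\ell}$ cover the set in question. Letting $\ell\to0$ proves all assertions.
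\end{proof}

\end{document}
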